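\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,url}
\usepackage[colorlinks=true]{hyperref}

\def\Spec{{\rm Spec}}
\def\RZ{{\rm RZ}}
\def\Aut{{\rm Aut}}
\def\bbA{{\mathbb A}}
\def\bbF{{\mathbb F}}
\def\bbG{{\mathbb G}}
\def\bbP{{\mathbb P}}
\def\bbQ{{\mathbb Q}}
\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\calA{{\mathcal A}}
\def\calC{{\mathcal C}}
\def\calI{{\mathcal I}}
\def\calJ{{\mathcal J}}
\def\calL{{\mathcal L}}
\def\calN{{\mathcal N}}
\def\calO{{\mathcal O}}
\def\calX{{\mathcal X}}
\def\calY{{\mathcal Y}}
\def\calZ{{\mathcal Z}}
\def\bfX{{\bf X}}
\def\bfY{{\bf Y}}
\def\gtp{{\mathfrak p}}
\def\ol{\overline}
\def\wt{\widetilde}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{exam}[subsubsection]{Example}

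\begin{document}

\title[Nagata's compactification for Deligne--Mumford morphisms]{On Nagata's compactification for Deligne--Mumford morphisms: mixed characteristic and the optimal class of bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nagata's compactification theorem for all quasi-compact and quasi-separated Deligne--Mumford stacks, including wild stacks in mixed characteristic. More generally, a separated Deligne--Mumford morphism of finite type has a relatively Deligne--Mumford compactification whenever the unit section of the inertia of the base is universally open. For bases of finite type over $\bbZ$ with separated diagonal and affine stabilizers, the theorem holds if and only if this condition is satisfied.
\end{abstract}

\maketitle

\section{Introduction}
Temkin and Tyomkin \cite{TT} used relative Riemann--Zariski spaces to show that a separated morphism of quasi-compact and quasi-separated (qcqs) algebraic spaces is an affine morphism followed by a proper one. They named stacks and group actions as the next cases to be treated. This paper settles the case of Deligne--Mumford stacks, with no tameness assumption and no ground field. We also determine which Artin stacks over $\bbZ$ with affine stabilizers can serve as the base.

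\subsection{The compactification problem}

\subsubsection{Terminology}
A morphism of algebraic stacks is {\em Deligne--Mumford} (DM) if its diagonal is unramified. By a {\em compactification} of a DM morphism $X\to S$ we always mean a factorization into an open immersion $X\to\ol X$ and a proper {\em DM} morphism $\ol X\to S$. We say that $S$ has the {\em compactification property} if every separated DM morphism of finite type $X\to S$ has a compactification.

\subsubsection{Schemes and algebraic spaces}
The compactification theorem for schemes is due to Nagata \cite{Nagata}, and Temkin \cite{Tem} strengthened it to the factorization theorem, which needs no finite type assumption. For algebraic spaces, compactifications were constructed by Conrad, Lieblich and Olsson \cite{CLO}, and the factorization theorem was proved in \cite{TT}.

\subsubsection{Stacks}
The closest earlier result is Rydh's compactification of strictly tame morphisms of DM stacks \cite[Theorem~F]{Rtame}, which covers characteristic zero. It rests on root stacks, tame \'etalification and \'etale d\'evissage. Rydh has also announced an \'etalification theorem in positive characteristic based on Artin--Schreier stacks, see the introduction of \cite{Rflat}. We do not use these results, but our use of roots of ideals and of d\'evissage follows his ideas.

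\subsection{Main results}

\subsubsection{Topologically DM stacks}
An algebraic stack $S$ is DM if and only if the unit section $S\to I_S$ of its inertia is an open immersion. We call $S$ {\em topologically DM} if the unit section is universally open. When the diagonal is separated, this says that a non-trivial automorphism never specializes to the identity. For example, $B\mu_p$ is topologically DM over $\bbF_p$ but not over $\bbZ$.

\begin{theor}\label{mainth}
Let $S$ be a qcqs algebraic stack which is DM or, more generally, topologically DM. Then any separated quasi-compact DM morphism $f\colon X\to S$ factors into an affine morphism $j\colon X\to\ol X$ and a proper DM morphism $\ol X\to S$. If $f$ is of finite type then $j$ can be chosen to be an affine open immersion.
\end{theor}

In particular, every separated DM stack of finite type over $\bbZ$ or $\bbZ_p$ is open in a proper DM stack. Theorem~\ref{modelth} restates the result for models, which is the form of the main theorem of \cite{TT}. The assumption on the base is optimal in the following sense.

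\begin{theor}\label{convth}
Let $S$ be an algebraic stack of finite type over $\bbZ$ or over a field of positive characteristic. Assume that its diagonal is quasi-compact and separated and that its stabilizers are affine. Then $S$ has the compactification property if and only if it is topologically DM.
\end{theor}

\begin{exam}
Let $G$ be a flat affine group scheme of finite type. The compactification property of $BG$ means that every separated DM stack of finite type with an action of $G$ has an equivariant DM compactification. Over a field of positive characteristic this holds if and only if $G$ is finite. Over $\bbZ$ it holds if and only if $G$ is \'etale.
\end{exam}

We do not classify bases with non-affine stabilizers, nor bases over $\bbQ$ with infinite stabilizers.

\subsection{Overview of the paper}

\subsubsection{Levels}
Let $X$ be a separated DM stack and let $Y$ be a compactification of its coarse space $U$. Near a point of the Riemann--Zariski space of $(Y,U)$ it is easy to extend $X$ to the boundary, but different extensions have different ramification and do not glue. They do glue once one adds to all of them a single, sufficiently deep, global ramification datum. Such data, which we call {\em levels}, are introduced in Section~\ref{rzsec}.

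\subsubsection{Wild ramification}
The main point, proved in Section~\ref{wildsec}, is that any local ramification is dominated by a level. Tame ramification is dominated by roots of ideals, and ideals extend. To extend the wild ramification of a polynomial $P$ we make it disappear gradually, by means of the equation
$$P(y^q)=\varpi h_z(y),\qquad h_z(y)=c\int_0^y\prod_{i=1}^n(1+z_is)^{p^i}ds.$$
Here $\varpi$ is small, $q$ is a large power of $p$, and $c$ is an integer prime to $p$. For $|z|\le 1$ the roots of this equation detect the ramification of $P$. When any of the $z_i$ becomes large enough, the right hand side takes over. The polynomial $h_z$ has integer coefficients and its degree on every disc is $1$ modulo $p$, which leaves no room for wild inertia. The argument uses no Frobenius morphism, and it is the same in equal and in mixed characteristic.

\subsubsection{Compactifications and counterexamples}
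In Section~\ref{mainsec} we pass from levels to stacks and prove Theorem~\ref{mainth}. Section~\ref{countersec} contains two constructions of non-compactifiable morphisms and the proof of Theorem~\ref{convth}.

\section{Riemann--Zariski spaces and inertia}\label{rzsec}

\subsection{Patches}

\subsubsection{Setup}\label{setup}
In Sections \ref{rzsec} and \ref{wildsec} we fix a noetherian scheme $Y$ with an ample invertible sheaf and an effective Cartier divisor $D\subset Y$. We set $U=Y\setminus D$ and denote a local equation of $D$ by $\pi$. We assume that either $Y$ is a $\bbQ$-scheme, and then we set $p=0$, or all points of $D$ have the same residue characteristic $p>0$.

A {\em blow up of $Y$} always means a $U$-admissible one. Blow ups form a filtered family closed under composition, and each of them satisfies the above assumptions. If $V$ is open in a blow up $Y'$, then a coherent ideal on $V$ which is trivial on $V_U=V\cap U$ extends to a coherent ideal on $Y'$ which is trivial on $U$. Hence it becomes invertible after a further blow up of $Y$.

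\subsubsection{Patches and neighborhoods}\label{qcsec}
A {\em patch} is a separated scheme $T$, \'etale and of finite type over a blow up $Y'$. It is {\em covering} if $T\to Y'$ is surjective. We freely replace $T$ by its pullback to a finer blow up $Y''$, which does not change $T_U$. Products of patches are formed over a common blow up.

Set $\RZ(T)=\varprojlim_{Y''}|T\times_{Y'}Y''|$. For $t\in\RZ(T)$ fix a geometric point over $t$. A {\em neighborhood} of $t$ is an affine \'etale neighborhood of this geometric point in some $T\times_{Y'}Y''$. A filtered limit of non-empty spectral spaces along spectral maps is non-empty \cite[Tag 0A2W]{stacks}. Therefore, if a neighborhood is chosen for each $t$, then finitely many of them cover $T$ after a blow up. We refer to this fact as {\em quasi-compactness}.

\subsubsection{Local rings}
Let $A_t$ be the colimit of the local rings of the blow ups $Y''$ at the images of $t$. Its strict henselization $B_t$ is the colimit of the rings $\calO(T')$ over the neighborhoods $T'$ of $t$. Set $\calO_t=B_t[1/\pi]$. Finitely presented data over $\calO_t$ are defined over $T'_U$ for some $T'$. The next lemma is a henselian form of the known description of these stalks, see \cite{Tem} and \cite[Chapter~0, \S8.7]{FK}.

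\begin{lem}\label{locallem}
(1) The rings $A_t[1/\pi]$ and $\calO_t$ are local, and $\calO_t$ is henselian. The residue field $K_t$ of $\calO_t$ is separable algebraic over that of $A_t[1/\pi]$.

(2) The ring $B_t$ is the preimage in $\calO_t$ of a strictly henselian valuation ring of $K_t$. Its value group is generated by the values of the elements of $A_t$ that divide a power of $\pi$.
\end{lem}
\begin{proof}
We omit the index $t$. If $\pi$ is a unit, the claims hold for the trivial valuation. Otherwise set $\gtp=\bigcap_n\pi^nA$. Since $\pi$ is not a zero divisor, $\pi\gtp=\gtp$. A finitely generated ideal of $A$ containing a power of $\pi$ is invertible, and hence is generated by one of its generators. Applying this to $(a,\pi^n)$, we see that any $a\notin\gtp$ divides a power of $\pi$. So $A[1/\pi]$ is local with maximal ideal $\gtp$. Applying it to $(a,b)$ with $a,b\notin\gtp$, we see that $A/\gtp$ is a valuation ring of $A[1/\pi]/\gtp$.

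The ring $B/\gtp B$ is the strict henselization of $A/\gtp$, so it is a valuation ring with the same value group \cite[Tag 0ASK]{stacks}. The ideal $\gtp B$ is also an ideal of $\calO$, and $\calO/\gtp B$ is the fraction field of $B/\gtp B$. The pair $(B,\gtp B)$ is henselian, and this property depends only on the ideal viewed as a non-unital ring \cite[Tag 09XI]{stacks}. Hence $\calO$ is a henselian local ring.
\end{proof}

\subsection{Inertial elements}

\subsubsection{Covers}
A {\em cover} is a finite \'etale surjective morphism. It is {\em split} if its source is a finite disjoint union of copies of open and closed subschemes of the target. Given covers $C$ and $C'$ of the same scheme, we say that $C$ {\em splits} $C'$ if $C\times C'\to C$ is split. A cover is {\em Galois} if it splits itself. The {\em Galois closure} of a cover is the scheme of orderings of its fibers.

\subsubsection{Inertial and wild elements}
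Let $R$ be a valuation ring, of any rank, with algebraically closed fraction field $\Omega$. We write the valuation multiplicatively. An automorphism $\sigma$ of $R$ is {\em inertial} if $|\sigma a-a|<1$ for all $a\in R$. It is {\em wild} if $|\sigma a-a|<|a|$ for all $a\in\Omega^\times$.

An {\em inertial} (resp. {\em wild}) {\em element} of a patch $T$ is a triple $g=(R,\sigma,\tau)$, where $\sigma$ is inertial (resp. wild) and $\tau\colon\Spec(R)\to T$ is a $\sigma$-invariant morphism taking the generic point to $T_U$. The {\em center} of $g$ is the image of the closed point. Inertial elements lift uniquely to blow ups. They also lift along surjective \'etale morphisms: $\tau$ lifts because $R$ is strictly henselian, and each lift is $\sigma$-invariant because it is so at the closed point.

We say that $g$ {\em fixes} a cover $C$ of $T_U$ if $\sigma$ fixes all $\Omega$-points of $C$ over $\tau$. In this case $g$ fixes the Galois closure of $C$ and every cover split by $C$.

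\subsubsection{Galois groups}\label{galsec}
For $t\in\RZ(T)$ set $G_t=\Aut(\ol{K}_t/K_t)$. By Lemma~\ref{locallem}, each element of $G_t$ defines an inertial element of $T$, and covers of $\Spec(\calO_t)$ correspond to non-empty finite $G_t$-sets. Thus a Galois cover $C$ splits $C'$ over $\calO_t$ if and only if every element of $G_t$ fixing $C$ fixes $C'$. The wild elements form the ramification subgroup of $G_t$. Its fixed field in $K_t^{\rm sep}$ is generated by roots $a^{1/m}$, where $a\in A_t$ divides a power of $\pi$ and $m$ is invertible in $A_t$; see \cite[\S5.3]{EP} and Lemma~\ref{locallem}(2).

\subsection{Levels}

\begin{defin}
A class $\calN$ of inertial elements of $Y$ is a {\em level} if there exist a covering patch $T$ and a Galois cover $C$ of $T_U$ such that an inertial element of $T$ fixes $C$ if and only if its image in $Y$ lies in $\calN$. We call $(T,C)$ a {\em chart} of $\calN$. A {\em wild level} is defined in the same way, using only wild elements.
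\end{defin}

For brevity, we say that an element of a patch lies in $\calN$ if its image does. Products of charts show that a finite intersection of levels is a level. By quasi-compactness, to prove that $\calN$ is a level it suffices to describe it by a cover in a neighborhood of each point of $\RZ(Y)$. The same remarks apply to wild levels.

\begin{lem}\label{rootlem}
Let $t$ be a point of $\RZ(T)$ lying over $D$, let $a\in A_t$ divide a power of $\pi$, and let $m\ge1$ be invertible in $A_t$. Then there exist a level $\calN$ and a neighborhood $T'$ of $t$ such that the inertial elements of $T'$ lying in $\calN$ fix the cover $x^m=a$.
\end{lem}
\begin{proof}
By \S\ref{setup}, some blow up $Y'$ carries an invertible ideal $\calI$ which is trivial on $U$ and is generated by $a$ near the image of $t$. Note that $Y'=U\cup Y'[1/m]$. Let $\calN$ consist of the elements that are centered in $U$ or fix the $m$-th roots of a local generator of $\calI$ at the center. If $m\in R^\times$ then an inertial automorphism fixes the $m$-th roots of every invariant unit. Hence the choice of generator is irrelevant, and $\calN$ is described on $Y'[1/m]$ by the roots of local generators. On $U$ it is described by the trivial cover.
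\end{proof}

\section{Construction of levels}\label{wildsec}

The aim of this section is the following theorem.

\begin{theor}\label{levelth}
For any patch $T$ and any cover $C$ of $T_U$ there exists a level $\calN$ such that every inertial element of $T$ lying in $\calN$ fixes $C$.
\end{theor}

We assume that $p>0$ until \S\ref{levelproofsec}.

\subsection{A family of tame polynomials}

\subsubsection{Definition}\label{thetasec}
Fix $n\ge1$. Set $k_i=p^i$ for $1\le i\le n$, set $d=1+k_1+\dots+k_n$ and $c=d!/(k_1!\cdots k_n!)$, and define
$$\Theta(\alpha,\beta;x)=c\int_0^x\prod_{i=1}^n(\alpha_is+\beta_i)^{k_i}ds\ \in\ \bbQ[\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n,x].$$
This polynomial is homogeneous of degree $k_i$ in $(\alpha_i,\beta_i)$, and a change of variable gives
\begin{equation}\label{transeq}
\Theta(\alpha,\beta;y+rx)-\Theta(\alpha,\beta;y)=r\,\Theta(r\alpha,y\alpha+\beta;x).
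\end{equation}
Together with the next lemma, this shows that $\Theta$ has degree prime to $p$ on every disc. Polynomials with this property are called tame in non-archimedean dynamics \cite{Tru}.

\begin{lem}\label{thetalem}
(1) The polynomial $\Theta$ has integer coefficients.

(2) If $\alpha_i,\beta_i$ lie in a field of characteristic $p$ and $(\alpha_i,\beta_i)\ne(0,0)$ for all $i$, then $\Theta(\alpha,\beta;x)$ is a non-zero polynomial whose degree is $1$ modulo $p$.
\end{lem}
\begin{proof}
For a multi-index $0\le j\le k$, the coefficient of $\alpha^j\beta^{k-j}x^{|j|+1}$ equals
$$\frac{c}{|j|+1}\prod_i\binom{k_i}{j_i}=\binom{d}{|j|+1}\cdot\frac{|j|!}{\prod_i j_i!}\cdot\frac{|k-j|!}{\prod_i(k_i-j_i)!},$$
which proves (1). The multinomial coefficient $c$ is prime to $p$, because there are no carries in the sum $1+p+\dots+p^n$ in base $p$. In (2), set $I=\{i:\alpha_i\neq0\}$ and $e=1+\sum_{i\in I}k_i$. The degree is at most $e$, and the coefficient of $x^e$ is $(c/e)\prod_{i\in I}\alpha_i^{k_i}\prod_{i\notin I}\beta_i^{k_i}\ne0$.
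\end{proof}

\subsubsection{The main estimate}
A wild automorphism cannot move a root of our equation by a distance in a certain interval.

\begin{prop}\label{gapprop}
Let $\sigma$ be a wild automorphism of $R$. Let $\varpi\in\Omega^\times$, $z\in\Omega^n$ and a non-constant monic polynomial $P\in R[x]$ be fixed by $\sigma$, and let $q>d+1$ be a power of $p$. Assume that
$$\lambda:=|\varpi|\prod_i\max(1,|z_i|)^{k_i}\le1\quad\text{and}\quad\left|\binom qj\right|\le|\varpi|^{d+1}\ \text{ for }1\le j\le d+1.$$
Then $F(y)=P(y^q)-\varpi\,\Theta(z,1;y)$ is a monic polynomial over $R$, and none of its roots satisfies $|\varpi|\le|\sigma y-y|\le\lambda$.
\end{prop}
\begin{proof}
The first claim holds because $\Theta$ has degree $k_i$ in $z_i$ and degree $d<q$ in $y$. Suppose that $y$ is a root and that $r=\sigma y-y$ satisfies $|\varpi|\le|r|\le\lambda$. Since $y\in R$, we have $|r|<1$. Hence $|q|<1$, and the residue characteristic is $p$. We count in two ways, with multiplicities, the roots $x\in R$ of
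$$F(y+rx)=\big(P((y+rx)^q)-P(y^q)\big)-\varpi r\,\Theta(rz,yz+1;x),$$
where we used \eqref{transeq}.

Choose $\mu_i$ with $|\mu_i|=\max(|rz_i|,|yz_i+1|)$. Considering the cases $|z_i|\ge1$ and $|z_i|<1$, we find that $|\mu_i|\ge|r|\max(1,|z_i|)$. Thus $\mu=\varpi r\prod_i\mu_i^{k_i}$ satisfies
$$|\mu|\ge\lambda|r|^d\ge|r|^{d+1}.$$
By homogeneity and Lemma~\ref{thetalem}, the last term of $F(y+rx)$ is $\mu$ times a polynomial over $R$ whose reduction has degree $1$ modulo $p$.

The first term is divisible in $R[x]$ by $(y+rx)^q-y^q$. The coefficients $\binom qjy^{q-j}r^j$ of the latter polynomial have absolute value at most $|r|^{d+2}$. This is clear for $j\ge d+2$, and for $1\le j\le d+1$ it follows from our assumption on $q$. Since $|r|^{d+2}<|\mu|$, the first term does not contribute to the reduction of $\mu^{-1}F(y+rx)$. So the number of roots in $R$ is $1$ modulo $p$.

On the other hand, $\sigma$ permutes the roots of $F$, and
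$$\sigma(y+rx)=y+r\Big(1+\frac{\sigma r}{r}\,\sigma x\Big).$$
Since $\sigma$ is wild, it permutes the roots $x\in R$ and adds $1$ to their residues. Their number is therefore divisible by $p$, a contradiction.
\end{proof}

\subsection{Cutting off wild ramification}

\subsubsection{Clusters of roots}
Let $W$ be open in a blow up of $Y$, let $F\in\calO(W_U)[y]$ be monic and non-constant, and let $\varpi\in\calO(W_U)^\times$. For an inertial element $g$ of $W$ set
$$\delta(g)=\max_{F(y)=0}|\sigma y-y|.$$
The polynomial $F$ may have multiple roots, so it need not define a cover. The next lemma supplies a substitute.

\begin{lem}\label{clusterlem}
Each $t\in\RZ(W)$ has a neighborhood $T$ with a cover $C$ of $T_U$ such that, for any inertial element $g$ of $T$, one has $\delta(g)\le|\varpi|$ if $g$ fixes $C$, and $\delta(g)\ge|\varpi|$ otherwise.
\end{lem}
\begin{proof}
The relation $|y-y'|\le|\varpi|$ divides the roots of $F$ in $\ol K_t$ into clusters, which are permuted by $G_t$. Let $G$ be the quotient of $G_t$ that acts faithfully on the clusters, and let $\calO'$ be the corresponding $G$-Galois extension of $\calO_t$. Over $K_t^{\rm sep}$ the polynomial $F$ factors according to the clusters, and the factors are defined over the residue field of $\calO'$. By Hensel's lemma, this lifts uniquely to a factorization $F=\prod_aF_a$ into monic polynomials over $\calO'$, and $G$ permutes the factors.

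Consider the element $(y-y')/\varpi$ of the finite free algebra $\calO'[y,y']/(F_a(y),F_b(y'))$. It is invertible if $a\neq b$. Let $\Phi$ be the product of its characteristic polynomials over all pairs with $a=b$. Let $\Psi$ be the product of the characteristic polynomials of its inverse over all pairs with $a\ne b$. Both products are $G$-invariant, and their roots in $\ol K_t$ have absolute value at most $1$. By Lemma~\ref{locallem}(2), their coefficients lie in $B_t$.

Choose a neighborhood $T$ such that $\calO'$ comes from a $G$-torsor $C\to T_U$, the equivariant factorization is defined over $C$, the above inverses exist, and $\Phi,\Psi$ have coefficients in $\calO(T)$. Given $g$, evaluate the $F_a$ at an $\Omega$-point of $C$ over $\tau$. Then two roots of the same factor are at distance at most $|\varpi|$, and roots of different factors are at distance at least $|\varpi|$. If $g$ fixes $C$ then $\sigma$ preserves each factor. Otherwise $\sigma$ permutes the factors by a non-trivial element of $G$, and so moves one of them.
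\end{proof}

\begin{prop}\label{cutprop}
Let $\eta$ be a point of a blow up $Y'$, and let $P$ be a monic polynomial of degree $m\ge1$ over $\calO_{Y',\eta}[1/\pi]$ with invertible discriminant. Then there exist an open neighborhood $Y_0$ of $\eta$ and a wild level $\calN$ such that every element of $\calN$ centered in $Y_0$ fixes the roots of $P$.
\end{prop}
\begin{proof}
Step 1. {\it Choice of the equation.} Choose a section $s$ of an ample sheaf $\calL$ such that $Y_0=Y'_s=\Spec(A)$ contains $\eta$, the equation $\pi$ is defined on $Y_0$, and $P$ is defined and has invertible discriminant over $A[1/\pi]$. Multiplying the roots by a power of $\pi$, we may assume that the non-leading coefficients of $P$ lie in $\pi A$. Let $\Delta\in A$ be the discriminant. Choose $e\ge1$ such that $\varpi=\pi^e$ lies in $\Delta^mA$, and then $M\ge 1$ such that $p^M\in\varpi^2A$.

For large $N$ there exist sections $s_1,\dots,s_n$ generating $\calL^N(-eD)$ such that the functions $w_i=s_i/s^N\in\varpi A$ include
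\begin{equation}\label{listeq}
\varpi,\qquad p^M/\varpi,\qquad a^e\ \text{ for each non-leading coefficient $a$ of $P$}.
\end{equation}
Use this $n$ in \S\ref{thetasec}, and set $z_i=w_i/\varpi\in A$. Choose a power $q>d+1$ of $p$ such that $p^{M(d+1)}$ divides $\binom qj$ for $1\le j\le d+1$. Set
$$F(y)=P(y^q)-\varpi\,\Theta(z,1;y)\in A[y].$$

Step 2. {\it The region $\lambda\le1$.} After a blow up $Y''\to Y'$, the morphism $(s^N:s_1:\dots:s_n)\colon U\to\bbP^n_\bbZ$ extends to $Y''$. Let $V\subseteq Y''$ be the preimage of $\bbA^n_\bbZ$. Then $V_U=(Y_0)_U$, and the $w_i$ are regular on $V$. Consider the ideal $\calJ=\prod_i(\varpi,w_i)^{k_i}$ on $V$. Refining $Y''$, we may assume that $\calJ$ and $\calJ+(\varpi^{d-2})$ are invertible. Let $\phi$ denote a local generator of $\varpi^{2-d}\calJ$. At each point of $V$ either $\phi$ or $\phi^{-1}$ is regular. For an element centered in $V$, the value $|\phi|$ is the quantity $\lambda$ of Proposition~\ref{gapprop}.

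Let $W\subseteq V$ be the open locus where $\phi$ is regular, and let $Z\subseteq W$ be the zero locus of $\phi$. Then $Z$ is closed in $V$, since its complement is the locus where $\phi^{-1}$ is regular. Moreover, $\phi$ divides each $w_i$ on $W$, because $w_i\varpi^{d-2}\in\calJ$. So $Z$ lies over the zero section of $\bbA^n_\bbZ$, which is closed in $\bbP^n_\bbZ$. It follows that $Z$ is closed in $Y''$.

Step 3. {\it The wild level.} Let $\calN$ consist of the wild elements that are centered outside $W$, or are centered in $W$ and satisfy $\delta(g)<|\varpi|$. Consider a wild element $g$ centered in $W$. It has $\lambda\le1$ and $|w_i|\le1$. By \eqref{listeq}, we have $P\in R[x]$ and $|p|^M\le|\varpi|$. So Proposition~\ref{gapprop} applies, and shows that $\delta(g)<1$ and that $\delta(g)$ does not lie in the interval $[|\varpi|,\lambda]$.

In particular, $\delta(g)\neq|\varpi|$. Hence the covers of Lemma~\ref{clusterlem} describe $\calN$ near each point of $\RZ(W)$. If $g$ is centered in $W\setminus Z$ then $\lambda=1$, and therefore $\delta(g)<|\varpi|$. Hence the trivial cover describes $\calN$ on the open set $Y''\setminus Z$. This proves that $\calN$ is a wild level.

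Step 4. {\it Elements of $\calN$ centered in $Y_0$ fix the roots of $P$.} This is a variant of Krasner's lemma. Such an element $g$ has $|z_i|\le1$ and $\lambda=|\varpi|\le1$. So it is centered in $W$, and $\delta(g)<|\varpi|$. Let $\theta$ be a root of $P$. If $\zeta^q=\theta$ then $|F(\zeta)|\le|\varpi|$, whence
$$\prod_{F(y)=0}|\theta-y^q|=\prod_{\zeta^q=\theta}|F(\zeta)|\le|\varpi|^q.$$
There are $qm$ factors on the left, so $|\theta-y^q|^m\le|\varpi|$ for some root $y$ of $F$. Since $\sigma$ preserves absolute values and $|\sigma y^q-y^q|<|\varpi|$, we obtain $|\sigma\theta-\theta|^m\le|\varpi|\le|\Delta|^m$. But $\sigma\theta\ne\theta$ would imply $|\Delta|\le|\sigma\theta-\theta|^2<|\sigma\theta-\theta|$.
\end{proof}

\subsection{Proof of Theorem~\ref{levelth}}\label{levelproofsec}
We now allow $p=0$.

\begin{proof}
Step 1. {\it There exists a wild level $\calN_1$ such that the wild elements of $T$ lying in $\calN_1$ fix $C$.} Assume that $p=0$. If $\sigma$ is wild and $\sigma^ma=a$, then $b=\sigma a-a$ satisfies $\sum_{i<m}\sigma^ib=0$. This sum has absolute value $|mb|$, so $b=0$. Thus wild elements fix all covers, and $\calN_1$ can be the class of all wild elements.

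Assume that $p>0$, and let $t\in\RZ(T)$. By Lemma~\ref{locallem}(1), there is a monic polynomial $P$ over $A_t[1/\pi]$ with invertible discriminant such that the Galois closure of the cover $P(x)=0$ splits $C$ over $\calO_t$. The same then holds over a neighborhood of $t$. Since $P$ is defined over a local ring of some blow up, Proposition~\ref{cutprop} gives a wild level whose elements fix $C$ over a smaller neighborhood. By quasi-compactness, a finite intersection of such wild levels is as required.

Step 2. {\it Adding roots.} Let $(T_1,C_1)$ be a chart of $\calN_1$. On the patch $T_2=T_1\times(T_1\sqcup T)$, let $C'$ be the pullback of $C_1$ from the first factor, and let $C''$ be the pullback of $C_1\sqcup C$ from the second. A wild element of $T_2$ that fixes $C'$ lies in $\calN_1$, and hence fixes $C''$.

Let $t\in\RZ(T_2)$. By \S\ref{galsec}, the product of $C'$ with finitely many covers $x^m=a$ splits $C''$ over $\calO_t$, and hence over a neighborhood of $t$. No roots are needed if $t$ lies over $U$. By Lemma~\ref{rootlem} and quasi-compactness, there is a level $\calN_2$ such that any inertial element of $T_2$ that lies in $\calN_2$ and fixes $C'$ also fixes $C''$.

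Let $\calN$ be the class of elements of $\calN_2$ having a lift to $T_1$ that fixes $C_1$. For such an element, all lifts to $T_1$ fix $C_1$ and all lifts to $T$ fix $C$. So the product of $(T_1,C_1)$ with a chart of $\calN_2$ is a chart of $\calN$, and $\calN$ is the required level.
\end{proof}

\section{Main results on compactification}\label{mainsec}

\subsection{From levels to stacks}

\subsubsection{Approximation}\label{apprsec}
We use the following results of Rydh \cite[Theorems C and D]{Rapr}. If $X\to S$ is a morphism of qcqs stacks, then $X$ is a filtered limit of finitely presented $S$-stacks $X_\alpha$ with affine transition morphisms. If $X\to S$ is separated and DM then so is $X_\alpha\to S$ for large $\alpha$. If $X\to S$ is of finite type then the morphisms $X\to X_\alpha$ can be taken to be closed immersions. Our stacks have quasi-finite diagonal, and for these the remaining separation hypothesis of \cite{Rapr} is removed in \cite[\S7]{HR}; see also \cite{Rabs}. The standard limit arguments are in \cite[Appendix~B]{Rapr}.

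\begin{theor}\label{extth}
Let $U\subseteq Y$ be as in \S\ref{setup}, and let $X\to U$ be a proper quasi-finite DM morphism. Then $X\to Y$ has a compactification.
\end{theor}
\begin{proof}
Step 1. {\it There exist a covering patch $T$ and a finite \'etale surjective morphism $E\to X\times_UT_U$, where $E$ is a scheme finite over $T_U$.} Let $t\in\RZ(Y)$. An affine \'etale presentation of $X\times_U\Spec(\calO_t)$ is quasi-finite over the henselian ring $\calO_t$. So it has an open and closed part which is finite over $\calO_t$ and contains the closed fiber. This part is finite \'etale and surjective over $X\times_U\Spec(\calO_t)$, because $X\to U$ is proper with finite diagonal. Spread it out and use quasi-compactness.

Step 2. {\it One can arrange that the cover
\begin{equation}\label{spliteq}
E\times_XE\to E\times_UT_U
\end{equation}
is split over $\calO_t$ for every $t\in\RZ(T\times T)$.} The target is finite over $(T\times T)_U$. So the cover splits over the strict henselization of $\calO_t$, and hence over a finite \'etale extension of $\calO_t$. By quasi-compactness, there exist a patch $T_2$ mapping onto $T\times T$ and a cover $C_2$ of $(T_2)_U$ over which \eqref{spliteq} is split. Apply Theorem~\ref{levelth} to $(T_2,C_2)$, and let $(T_1,C_1)$ be a chart of the resulting level $\calN$. We claim that $T^+=T\times T_1$ and $E^+=E\times_UC_1$ are as required.

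Let $t\in\RZ(T^+\times T^+)$, and lift $\Spec(B_t)\to T\times T$ to $T_2$. Over $\calO_t$ we have the cover $C_2$ and the two pullbacks $C_1'$ and $C_1''$ of $C_1$. An element of $G_t$ fixing $C'_1$ lies in $\calN$, so it fixes $C_1''$ and $C_2$. Thus $C'_1$ splits both of them. The morphism \eqref{spliteq} for $E^+$ is, over $\calO_t$, the composition
$$(E\times_XE)\times C_1'\times C_1''\to(E\times_XE)\times C_1'\to(E\times_UT_U)\times C_1',$$
and both of these covers are split.

Step 3. {\it Construction of a separated and universally closed extension.} Replace $Y$ by a blow up so that $T$ is \'etale over $Y$ and \eqref{spliteq} is split \'etale locally on $T\times T$. Let $\ol E$ be the normalization of $T$ in $E$, and let $\ol E_1$ be the normalization of $T\times T$ in $E\times_XE$. Their restrictions to $U$ are $E$ and $E\times_XE$. Normalization commutes with \'etale base change \cite[Tag 03GV]{stacks} and takes split covers to split covers. Hence $\ol E_1\to\ol E\times_YT$ is finite, \'etale and surjective. By symmetry, both projections $\ol E_1\to\ol E$ are \'etale.

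It follows that $\ol E_1\times_{\ol E}\ol E_1$ is \'etale over $\ol E$, so it is integrally closed in its restriction to $U$. Being integral over $T\times T\times T$, it is the normalization of this scheme in $E\times_XE\times_XE$. By functoriality of normalization, $\ol E_1\rightrightarrows\ol E$ is an \'etale groupoid. Its quotient $\calZ$ is a qcqs DM stack over $Y$ with $\calZ_U=X$.

The morphism $\ol E_1\to\ol E\times_Y\ol E$ is integral and of finite type, so $\calZ\to Y$ is separated. The morphism $\ol E\to\calZ\times_YT$ is surjective, since its pullback to $\ol E\times_YT$ is $\ol E_1\to\ol E\times_YT$. As $\ol E\to T$ is integral, $\calZ\to Y$ is universally closed.

Step 4. {\it Passing to finite type.} By \S\ref{apprsec}, there is an affine morphism $\calZ\to\calZ_0$ to a separated DM stack of finite type over $Y$, and we may assume that it is schematically dominant. It is universally closed, hence integral and surjective. So $\calZ_0\to Y$ is proper. The $\calO_{\calZ_0}$-algebra defining $\calZ$ is the union of its coherent subalgebras, and it is coherent over $U$. The spectrum of a large enough coherent subalgebra is a compactification of $X\to Y$.
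\end{proof}

\subsection{Deligne--Mumford stacks over $\bbZ$}

\subsubsection{\'Etale neighborhoods}
Let $S_1$ be open in a stack $S$. An {\em \'etale neighborhood} of $S\setminus S_1$ is an \'etale morphism $S'\to S$ which is an isomorphism over the reduced complement of $S_1$. By \cite[Theorem~B]{Rdev}, $S$ is then the pushout of $S_1\leftarrow S_1\times_SS'\to S'$. Conversely, by \cite[Theorem~C]{Rdev}, the pushout of an \'etale morphism and an open immersion always exists and is of this form.

\begin{lem}\label{gluelem}
Let $S'\to S$ be an \'etale neighborhood of $S\setminus S_1$, where all stacks are finitely presented over $\bbZ$.

(1) Let $X\to S$ be a separated DM morphism of finite type which is proper over $S_1$. If its base change to $S'$ has a compactification, then so does $X\to S$.

(2) If $S_1$ and $S'$ have the compactification property, then so does $S$.
\end{lem}
\begin{proof}
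We denote restriction to $S_1$ by the index $1$ and base change to $S'$ by a prime.

(1) Choose a compactification $Q$ of $X'\to S'$ in which $X'$ is dense. Then $Q_1=X'_1$ by properness. Let $\ol X$ be the pushout of $X_1\leftarrow X'_1\to Q$. The universal properties give morphisms $X\to\ol X\to S$. The morphism $Q\to\ol X\times_SS'$ is \'etale, and it is an isomorphism over $S_1$ and over the reduced complement of $S_1$. Hence it is an isomorphism. So $X\to\ol X\to S$ becomes a compactification over the \'etale covering $S_1\sqcup S'$, and therefore is one.

(2) Given $X\to S$, choose a compactification $\ol X_1$ of $X_1\to S_1$, and glue $X$ and $\ol X_1$ along $X_1$ to a stack $X^+$. It is separated over $S$, because $X\times_SX$ and $\ol X_1\times_S\ol X_1$ cover $X^+\times_SX^+$. Now apply (1) to $X^+$.
\end{proof}

\begin{theor}\label{absth}
If $X$ is a separated DM stack of finite type over $\bbZ$, then $X\to\Spec(\bbZ)$ has a compactification.
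\end{theor}
\begin{proof}
By \cite{KM}, there is a proper quasi-finite morphism $X\to U$ to the coarse space, which is separated and of finite type. By \cite{CLO} or \cite{TT}, $U$ is open in a proper algebraic space $Y$ over $\bbZ$. Let $Y_1\supseteq U$ be a maximal open subspace of $Y$ such that $X\to Y_1$ has a compactification $\ol X_1$. We may assume that $X$ is dense in $\ol X_1$, so that $\ol X_1\times_YU=X$.

Suppose that $Y_1\ne Y$. By \cite[5.7.6]{RG}, there exist an open $Y_2\supsetneq Y_1$ with $Y_2\setminus Y_1$ irreducible and a quasi-affine \'etale neighborhood $Y'\to Y_2$ of $Y_2\setminus Y_1$. The coarse space $M$ of $\ol X_1$ is proper over $Y_1$, and $M\to Y_1$ is an isomorphism over $U$. By \cite[5.7.12]{RG}, some $U$-admissible blow up $\wt Y_1\to Y_1$ factors through $M$. The stack $X^+=\ol X_1\times_M\wt Y_1$ is proper and quasi-finite over $\wt Y_1$, and contains $X$ as an open substack. Extend the blow up to $Y_2$ and then blow up the complement of $\wt Y_1$. This gives a projective morphism $\wt Y_2\to Y_2$ such that $\wt Y_1$ is the complement of a Cartier divisor in $\wt Y_2$.

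If the generic point of $Y_2\setminus Y_1$ has positive characteristic, the pair $\wt Y_1\times_YY'\subseteq\wt Y_2\times_YY'$ is as in \S\ref{setup}. By Theorem~\ref{extth}, $X^+\times_YY'\to Y'$ has a compactification. If the characteristic is zero, we obtain such a compactification over $\bbQ$, and hence over some $\bbZ[1/N]$. In this case we replace $Y'$ by $Y'[1/N]$ and $Y_2$ by $Y_1\cup Y_2[1/N]$. In both cases $X^+\to Y_2$ has a compactification by Lemma~\ref{gluelem}(1). This contradicts the maximality of $Y_1$.
\end{proof}

\subsection{Topologically Deligne--Mumford bases}

\subsubsection{Basic properties}\label{topsec}
A qcqs topologically DM stack $S$ has quasi-finite diagonal, because the identity is an open point of each stabilizer. If $X\to S$ is DM then $X$ is topologically DM too. Indeed, its unit section is the open immersion $X\to I_{X/S}$ followed by a base change of $S\to I_S$.

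Next, write $S=\varprojlim S_\alpha$ as in \S\ref{apprsec}, with $S_\alpha$ finitely presented over $\bbZ$. Then $S_\alpha$ is topologically DM for large $\alpha$. Indeed, $I_S=\varprojlim I_{S_\alpha}$, and the unit sections are pullbacks of each other because the transition morphisms are representable. A finitely presented monomorphism is universally open if and only if it is a surjective closed immersion followed by an open immersion, and this property descends to a finite stage.

\subsubsection{Removing infinitesimal stabilizers}
Universal morphisms to DM stacks are studied in \cite{Landi}. We only need the following direct construction.

\begin{lem}\label{flatlem}
Let $X$ be a topologically DM stack of finite type over $\bbZ$ with finite diagonal. Then there is a quasi-finite morphism with infinitesimal relative stabilizers from $X$ to a separated DM stack $X^\flat$ of finite type over $\bbZ$.
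\end{lem}
\begin{proof}
We first construct a representable \'etale surjection $X'\to X$ such that $X'$ is of finite type and has finite diagonal and infinitesimal stabilizers. By \cite[Theorem~4.1]{HR}, for this purpose we may assume that $X$ has a finite flat covering by an affine scheme $V$. Pass to a strict henselization $H$ of the coarse space, and replace $V$ by one of its connected components. On finite $H$-schemes the functor $\pi_0$ commutes with fiber products. So $\Gamma=\pi_0(V\times_XV)$ is a finite group, and the morphism of groupoids $V\times_XV\to\Gamma$ defines a $\Gamma$-torsor $X'\to X$. Over the closed point of $H$ the stabilizers of $X'$ are infinitesimal. The complement of the unit section in $I_{X'}$ is closed, so it has closed image in $H$, and hence it is empty. We spread this out to an \'etale neighborhood in the coarse space and take a finite disjoint union.

Set $X''=X'\times_XX'$, and let $U'$ and $U''$ be the coarse spaces of $X'$ and $X''$. The projections $X''\to X'$ are representable and \'etale. They induce open immersions of infinitesimal stabilizers, that is, isomorphisms. An \'etale stabilizer preserving morphism between stacks with finite inertia is the pullback of an \'etale morphism of coarse spaces \cite[\S6]{Rquot}. Hence $U''\rightrightarrows U'$ is an \'etale groupoid. Its quotient $X^\flat$ receives a morphism from $X$ whose pullback to $U'$ is $X'\to U'$. Finally, $U''\to U'\times U'$ is finite because $X''\to X'\times X'$ is finite. So $X^\flat$ is separated.
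\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainth}]
Step 1. {\it $S$ has the compactification property if it is of finite type over $\bbZ$ with finite diagonal.} Let $X\to S$ be separated, DM and of finite type. Choose $X\to X^\flat$ by Lemma~\ref{flatlem}, and a compactification $Q$ of $X^\flat$ by Theorem~\ref{absth}. The morphism $X\to Q\times S$ is quasi-finite and separated. It is representable, because its relative stabilizers are both infinitesimal and \'etale. By Zariski's main theorem \cite[16.5]{LMB}, $X$ is open in a stack finite over $Q\times S$. This stack is proper and DM over $S$.

Step 2. {\it $S$ has the compactification property if it is finitely presented over $\bbZ$.} The diagonal of $S$ is quasi-finite. By \cite[Theorem~4.1 and \S3]{HR}, there exist open substacks $\emptyset=S_0\subseteq\dots\subseteq S_r=S$ and \'etale neighborhoods $S'_i\to S_i$ of $S_i\setminus S_{i-1}$ such that each $S'_i$ is open in a stack with a finite flat affine covering. In particular, $S'_i$ has finite diagonal, and Step 1 applies to it. Now use Lemma~\ref{gluelem}(2) and induction.

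Step 3. {\it The general case.} By \S\ref{apprsec}, there is an affine morphism $X\to X_0$ with $X_0\to S$ separated, DM and finitely presented. If $f$ is of finite type, we take $X\to X_0$ to be a closed immersion. By \S\ref{topsec}, $X_0\to S$ is the pullback of a separated DM morphism of finite type whose target is as in Step 2. Compactify that morphism, blow up the boundary to make the open immersion affine, and pull back to $S$. We obtain a compactification $\ol X_0$ of $X_0\to S$ such that $X\to\ol X_0$ is affine. The schematic image $\ol X$ of $X$ in $\ol X_0$ is as required.
\end{proof}

\subsection{Modifications of models}
We extend the terminology of \cite{TT}. In this subsection all stacks are qcqs and topologically DM, and all morphisms are DM. A {\em model} $\bfX$ is a separated schematically dominant morphism $\calX\to X$, and it is {\em affine} if this morphism is affine. A morphism of models $\bfY\to\bfX$ is a {\em quasi-modification} if $\calY\to\calX$ is an open immersion, $Y\to X$ is separated and of finite type, and $\calY\to\calX\times_XY$ is proper. It is a {\em modification} if $\calY=\calX$ and $Y\to X$ is proper. The restriction of $\bfX$ to a quasi-compact open substack of $X$ is an {\em open submodel}.

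\begin{theor}\label{modelth}
For any quasi-modifications $\bfY_1,\dots,\bfY_r$ of a model $\bfX$, there is an affine modification $\bfX'$ of $\bfX$ that contains a modification of each $\bfY_i$ as an open submodel.
\end{theor}
\begin{proof}
For $\bfY=\bfY_i$ we first construct a factorization $\calX\to X^*\to X$ with $X^*\to X$ proper, and an open substack $Y^*\subseteq X^*$ with preimage $\calY$, such that $\calY\to Y$ extends to a proper $X$-morphism $Y^*\to Y$.

We may assume here that $\calX\to X$ is of finite type. Indeed, write $\calX=\varprojlim\calX_\alpha$ with $\calX_\alpha\to X$ separated and of finite type and $\calX\to\calX_\alpha$ affine and schematically dominant. Embed $Y$ as a closed substack into a finitely presented $X$-stack $Y^+$. For large $\alpha$ the substack $\calY$ descends to an open $\calY_\alpha\subseteq\calX_\alpha$, and $\calY\to\calX\times_XY^+$ descends to a proper morphism $\calY_\alpha\to\calX_\alpha\times_XY^+$. The latter factors through $\calX_\alpha\times_XY$ by schematic dominance, and it suffices to treat $\calX_\alpha$.

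Now let $Y^*$ be a compactification of $\calY\to Y$. Since $\calY\to\calX\times_XY^*$ is proper, the gluing of $\calX$ and $Y^*$ along $\calY$ is separated over $X$. Take $X^*$ to be its compactification.

Finally, use Theorem~\ref{mainth} to factor $\calX\to X_1^*\times_X\dots\times_XX_r^*$ into an affine schematically dominant morphism $\calX\to X'$ and a proper morphism. The preimages of the $Y_i^*$ in $X'$ define the required submodels.
\end{proof}

\section{Bases without the compactification property}\label{countersec}

In this section $S$ is as in Theorem~\ref{convth}.

\subsection{Degenerating automorphisms}

\begin{prop}\label{torsprop}
Let $V$ be an integral scheme of finite type over $S$. Assume that $V\to S$ has an automorphism $\gamma$ of finite order $m>1$ which is trivial at some point of $V$. Then $S$ does not have the compactification property.
\end{prop}
\begin{proof}
Let $\calA$ be the automorphism group of $V\to S$, a separated group space over $V$. Blow up the closed subscheme $\{\gamma=1\}$, normalize, and shrink around a generic point of the exceptional divisor. We may then assume that $V$ is regular and affine, that $\gamma$ is trivial along a regular integral divisor $\{\pi=0\}$, and that $\gamma$ has order $m$ at all other points. We may also assume that the schematic image $G$ of $(\bbZ/m)_V\to\calA$ is a finite flat subgroup, since this holds over a discrete valuation ring.

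Consider the regular integral scheme $T=\{zw=\pi\}\subset\bbA^2_V$, and set $T^\circ=T_z\cup T_w$. Glue $\bbZ/m$ over $T_z$ and $G$ over $T_w$ to a finite flat group scheme $G'$ over $T^\circ$. The homomorphism $G'\to\calA$ has unramified kernel, so it defines a separated DM morphism of finite type $X=BG'\to S$. Suppose that it has a compactification $\ol X$.

The proper DM stack $\ol X\times_ST$ over $T$ has a section over $T^\circ$, given by the trivial torsor. Take a finite covering of the closure of its image by a scheme \cite[16.6]{LMB}, and normalize a dominant component in a large enough finite field extension. We obtain a proper surjective morphism $Z\to T$ with $Z$ normal and integral, and a morphism $Z\to\ol X\times_ST$ generically isomorphic to the section. Since $Z$ is normal and the diagonal of $\ol X\to S$ is finite, this isomorphism extends over the preimage of $T^\circ$.

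The lifts of $\gamma$ to automorphisms of $Z\to\ol X$ form a finite unramified $Z$-scheme. The generator of $\bbZ/m$ gives a section $\gamma'$ of it over the preimage of $T^\circ$, and $\gamma'$ extends to $Z$ by normality. Over the reduced subscheme $Z_0=\{\pi=0\}$ the identity is a second section. So the locus $Z_1\subseteq Z_0$ where $\gamma'=1$ is open and closed. It contains all points over $\{z=0,w\ne0\}$ and no point over $\{w=0,z\ne0\}$.

Let $Z\to T'\to T$ be the Stein factorization. Then $Z_1$ is the preimage of an open and closed subset of $\{\pi=0\}\subset T'$. By going down, a point of $T'$ over $\{z=w=0\}$ has generizations over the generic points of both $\{z=0\}$ and $\{w=0\}$. This is a contradiction.
\end{proof}

\begin{exam}
The simplest case is $S=B\mu_2$ over $\bbZ$, with $V=\Spec(\bbZ)$ and $\gamma=-1$. Here $X$ is a gerbe over the complement of a closed point in $\Spec(\bbZ[z,w]/(zw-2))$.
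\end{exam}

\subsection{The multiplicative group}
Over a field of characteristic $p$ no non-trivial root of unity specializes to $1$, so $\bbG_m$ needs a different argument. We use the version of Sumihiro's theorem due to Alper, Hall and Rydh \cite{AHR}. It states that if a torus acts on a quasi-separated DM stack of finite type over an algebraically closed field, then each rational point has an affine \'etale neighborhood which is equivariant after the action is reparameterized by an isogeny of the torus.

\begin{prop}\label{gmprop}
Over a field $k$ of characteristic $p>0$ there is a smooth separated DM surface with an action of $\bbG_m$ that has no equivariant DM compactification.
\end{prop}
\begin{proof}
Let $\calC$ be the stack quotient of $\bbP^1_y$ by $y\mapsto y+1$. The function $u=1/(y^p-y)$ defines a proper morphism $\calC\to\bbP^1_u$ which is an isomorphism away from $u=0$. Let $\bbG_m$ act on $\bbA^2$ by $t(z,w)=(tz,t^{-1}w)$, and set $u=zw$. Glue $\{z\ne0\}$ and $\{w\neq0\}\times_{\bbP^1_u}\calC$ along $\{u\ne0\}$. The result $M$ is a smooth DM surface with an action of $\bbG_m$, and it is proper over $\bbA^2\setminus\{0\}$.

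Suppose that $\ol M$ is an equivariant DM compactification. We may assume that $k$ is algebraically closed. By \cite{AHR}, there exist $e\ge1$ and an \'etale surjection $W\to\ol M$ from an affine $\bbG_m$-scheme which is equivariant for the action $t*x=t^ex$ on $\ol M$.

Let $K$ be the union of the Hahn series fields $k((u^\Gamma))$ over the finitely generated subgroups $\Gamma\subset\bbR$, and let $\Omega$ be its algebraic closure. The valuation ring $K^\circ$ is strictly henselian. The equation $y^p-y=1/u$ has no solution in $K$, since its solutions in $k((u^\bbR))$ are $\sum_{i\ge1}u^{-1/p^i}+\bbF_p$. For $a\in\bbR$ set $\xi_a=u^a*(1,u)\in M(K)$. Let $J$ be the set of $a$ such that $\xi_a$ extends to a $K^\circ$-point of $\ol M$. Clearly $0\in J$. The point $\xi_{1/e}=(u,1)$ extends to an $\Omega^\circ$-point of $M$. By separatedness, an extension over $K^\circ$ would also lie in $M$. It would give a point of $\calC(K^\circ)$, and so a solution of the above equation. Hence $1/e\notin J$. We obtain a contradiction by showing that $J$ is open and closed.

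Fix $a$. The point $\xi_a$ extends over $\Omega^\circ$; let $x\in\ol M(k)$ be its reduction. For an indeterminate $t$, the point $t*x$ extends over the valuation ring of an algebraic closure of $k((t))$, and this extension lifts to $W$. All lifts of $x$ to $W$ are $k$-rational, so generically this lift equals $t\wt x$ for a lift $\wt x\in W(k)$ of $x$. Thus the homogeneous functions of negative weight vanish at $\wt x$. Lift $\xi_a$ to a point $\wt\xi\in W(\Omega^\circ)$ with reduction $\wt x$. Since $\calO(W)$ has finitely many homogeneous generators, there is $\varepsilon>0$ such that $u^b\wt\xi\in W(\Omega^\circ)$ for $0\le b\le\varepsilon$.

For such $b$ we have $a+b\in J$ if and only if the lift $u^b\wt\xi$ of $\xi_{a+b}$ is $K$-rational. Indeed, an integral $K$-point of $W$ is a $K^\circ$-point, and conversely all $\Omega^\circ$-lifts of a $K^\circ$-point along an \'etale morphism are defined over $K^\circ$. As $u^b\in K$, this condition does not depend on $b$. The same argument with $t^{-1}$ in place of $t$ treats small negative $b$.
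\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{convth}]
One implication follows from Theorem~\ref{mainth}. Assume that $S$ is not topologically DM.

Case 1. {\it All stabilizers are finite.} On a smooth presentation of $I_S$ by a noetherian scheme, the locus where the tautological automorphism is trivial is closed but not open. So it meets an irreducible component $V$ without containing it. Give $V$ the reduced structure. The automorphism has finite order at the generic point, and hence on $V$. Thus Proposition~\ref{torsprop} applies.

Case 2. {\it Some stabilizer is infinite.} The points with infinite stabilizer form a closed set, so one of them is given by a morphism of finite type $\Spec(k)\to S$. The field $k$ has positive characteristic. After a finite extension of $k$, the stabilizer contains $\bbG_a$ or $\bbG_m$. If it contains $\bbG_a$, Proposition~\ref{torsprop} applies to the tautological automorphism over $V=\bbG_a$. If it contains $\bbG_m$, we have a representable separated morphism of finite type $B\bbG_m\to S$. Set $X=[M/\bbG_m]$, with $M$ as in Proposition~\ref{gmprop}. If $X\to S$ had a compactification $\ol X$, then $X\to\ol X\times_SB\bbG_m$ would be an immersion. Its schematic image would be a compactification of $X\to B\bbG_m$, and no such compactification exists.
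\end{proof}

\end{document}
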